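\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Boundaries of rotation domains]{Critical points on the boundaries of rotation domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
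Herman's conjecture asserts that a cycle of Siegel disks or Herman rings of a rational map has a critical point on its boundary if the rotation number is Diophantine or, more generally, is a Herman number.
We prove the conjecture, and we prove it for relatively compact rotation domains of arbitrary holomorphic maps.
The main step shows that a map without critical points on such a boundary is injective there.
We also show that, for every rotation number, the Siegel compacta of an irrationally indifferent fixed point of a rational map accumulate at a critical point.
\end{abstract}

\maketitle

\section{Introduction and main results}

Cycles of rotation domains are the only cycles of Fatou components of a rational map that contain no critical point.
Whether a critical point can be found on the boundary instead is a question that goes back to Douady \cite{D1} and gave the title to Herman's paper \cite{H2}.
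For some Liouville rotation numbers the answer is negative, see \cite{D2}.
Herman's conjecture, as it is usually called, says that the answer is positive whenever the rotation number forces analytic circle diffeomorphisms to be analytically linearizable.
Theorem \ref{thm-m} below confirms the conjecture.

The obstacle has been known since \cite{H2}. A map can be injective on a domain and locally injective on its boundary, and yet send two distant boundary points to the same place. Theorem \ref{thm-mainstep} says that this never happens for a rotation domain.

\subsection{Rotation domains and Herman numbers}

Let $f:U\to\hC$ be a holomorphic map on an open subset $U$ of the Riemann sphere.
Its Fatou set consists of the points near which all iterates $f^n$, $n\ge 0$, are defined and form a normal family.

\begin{definition}\label{d-rot}
A component $\Delta$ of the Fatou set, periodic of period $p$, is a \emph{rotation domain} if $f^p:\Delta\to\Delta$ is conformally conjugate to a rotation $w\mapsto e^{2\pi i\alpha}w$, with $\alpha$ irrational, of the unit disk $\D$ or of an annulus $\{a<|w|<1\}$, $a>0$.
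In the first case $\Delta$ is a \emph{Siegel disk}, in the second a \emph{Herman ring}. The number $\alpha$ is its \emph{rotation number}.
\end{definition}

\begin{definition}\label{d-H}
An irrational number $\alpha$ is a \emph{Herman number}, written $\alpha\in\HH$, if every orientation preserving real analytic diffeomorphism of the circle with rotation number $\alpha$ is analytically conjugate to a rotation.
\end{definition}

By the theorem of Herman and Yoccoz \cite{H1}, \cite{Y}, all Diophantine numbers belong to $\HH$. An arithmetic description of $\HH$ is given in \cite{Y}.
The rotation number of a Herman ring is defined only up to sign, which does no harm because $\HH=-\HH$.

\subsection{Main result}

\begin{theorem}\label{thm-m}
Let $\Delta$ be a rotation domain of period $p$ of a holomorphic map $f:U\to\hC$, and let $\Gamma$ be a component of $\partial\Delta$. Assume that
\begin{enumerate}
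\item[(h1)] $f^p$ is defined in a neighborhood of $\Gamma$,
\item[(h2)] the rotation number of $\Delta$ belongs to $\HH$.
\end{enumerate}
Then one of the sets $\Gamma,f(\Gamma),\dots,f^{p-1}(\Gamma)$ contains a critical point of $f$.
\end{theorem}

Condition (h1) holds as soon as the cycle of $\Delta$ is relatively compact in $U$. Taking $U=\hC$ and $U=\C$, we get the following.

\begin{coro}\label{c-m}
(a) Every cycle of Siegel disks or Herman rings of a rational map, with rotation number in $\HH$, has a critical point on its boundary.

(b) Every cycle of Siegel disks or Herman rings of a transcendental entire or meromorphic function, with rotation number in $\HH$, is unbounded or has a critical point on its boundary.
\end{coro}

\begin{remark}\label{r-history}
The earlier results known to us restrict the boundary, the map or the rotation number.

\emph{The boundary.} Ghys \cite{G} treated boundaries that are Jordan curves, and Herman \cite{H2} boundaries on which the map is injective. For a Diophantine Siegel disk of a polynomial, Rogers \cite{R} showed that a boundary without critical points would have to be an indecomposable continuum of the Lakes of Wada type.

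\emph{The map.} Herman \cite{H2} settled the cases of $z^d+c$ and of exponential maps. Ch\'eritat and Roesch \cite{CR} settled polynomials with two finite critical values. Benini and Fagella \cite{BF} obtained analogues for a class of entire functions with two singular values.

\emph{The rotation number.} For Siegel disks with $\alpha$ of bounded type, a set of numbers of measure zero, Theorem \ref{thm-m} is due to Graczyk and \'Swi\k{a}tek \cite{GS}; see also \cite{Z1}. For polynomials and almost every $\alpha$, see \cite{PZ} and \cite{Z2}.

To our knowledge, Corollary \ref{c-m}(a) was open already for Diophantine Siegel disks of polynomials of degree four.
\end{remark}

\begin{remark}
For quadratic polynomials one also expects the converse, namely that the critical point lies on the boundary of the Siegel disk only if $\alpha\in\HH$. It is known for rotation numbers of high type \cite{Che}, \cite{SY}. We do not address the converse here.
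\end{remark}

Theorem \ref{thm-m} rests on the next statement, in which the arithmetic of $\alpha$ plays no role.

\begin{theorem}\label{thm-mainstep}
Let $f$, $\Delta$, $p$, $\Gamma$ be as in Theorem \ref{thm-m}, and assume only (h1). If $f^p$ has no critical point on $\Gamma$, then $f^p$ is injective in a neighborhood of $\Gamma$.
\end{theorem}

\begin{remark}\label{r-levin}
The proof has a parallel in Levin's paper \cite{L}. There a completely invariant compact set of a map of degree $d\ge2$ is shown, under suitable assumptions, to have a neighborhood on which the map is polynomial-like. The decisive step is a comparison of masses. Inverse branches preserve the compact set, so they act on a conformally natural measure attached to it, the harmonic measure. If the good neighborhood did not exist, they would produce more mass than there is.

Theorem \ref{thm-mainstep} is a counterpart of that result in degree one, and we also compare masses, but with a different measure. The harmonic measure of a rotation domain does not detect whether two boundary points are identified. We therefore weigh the small loops that meet an invariant continuum, using the Brownian loop measure of Lawler and Werner \cite{LW}. The boundary distortion inequality used in \cite{L} corresponds here to a count of the lifts of a loop.

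Loop measures are a familiar tool for comparing a curve with its conformal images, see \cite{LSW}, \cite{W}. A count of mass of a related kind, with hyperbolic area, underlies the recent work on wandering domains \cite{Ye}, \cite{PRW}.
\end{remark}

\subsection{Arbitrary rotation numbers}

Let $z_0$ be an irrationally indifferent fixed point of $f$, linearizable or not. A \emph{Siegel compactum} of $z_0$ is a continuum $K\ni z_0$, not reduced to a point, such that $\hC\setminus K$ is connected, $f(K)=K$ and $f$ is injective in a neighborhood of $K$. P\'erez-Marco \cite{PM} proved that such sets always exist. At a Cremer point they are called hedgehogs.

\begin{theorem}\label{thm-hedgehog}
Let $z_0$ be an irrationally indifferent fixed point of a rational map $f$ of degree at least two.

(a) If $z_0$ is the center of a Siegel disk $\Delta$ with no critical point on its boundary, then $\overline\Delta$ is a Siegel compactum. In particular, $\partial\Delta$ has exactly two complementary components.

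(b) The closure of the union of all Siegel compacta of $z_0$ contains a critical point of $f$.
\end{theorem}

The set in (b) is known as the mother hedgehog, and (b) answers for all rational maps the question of Childers \cite{Chi} whether it reaches a critical point. For quadratic polynomials see \cite{Chi}, and see \cite{DL} for a much finer description in that case.

\subsection{Description of the paper}

Section \ref{s-continua} contains the count of loops. It gives Proposition \ref{p-inj}, a lower bound for the width of a neighborhood of an invariant continuum on which the map is injective. Theorem \ref{thm-mainstep} is deduced from it in Section \ref{s-mainstep}. Theorems \ref{thm-m} and \ref{thm-hedgehog} are proved in Sections \ref{s-thm-m} and \ref{s-hedgehog}.

Appendix \ref{a-loops} gives the three properties of the loop measure that we need. Appendix \ref{a-circle} treats the circle maps associated to the complementary components of an invariant continuum.

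\section{On invariant continua}\label{s-continua}

We write $B(x,r)$ for the open Euclidean disk. The point of the following statement is that $\eps$ does not depend on the set $W$.

\begin{prop}\label{p-inj}
Given $R,\delta>0$ and $L\ge1$, there is $\eps>0$ with the following property. Let $f:U\to\C$ be holomorphic on an open set $U\subset\C$, and let $X\subset B(0,R)$ be a continuum such that
\begin{enumerate}
\item[(x1)] $f(X)=X$, and $f$ maps some open set $W$ with $X\subset W\subset U$ bijectively onto itself,
\item[(x2)] for every $x\in X$ we have $B(x,\delta)\subset U$ and
$$L^{-1}|z-z'|\le|f(z)-f(z')|\le L|z-z'|,\qquad z,z'\in B(x,\delta).$$
\end{enumerate}
Then $f$ is injective in the $\eps$-neighborhood of $X$.
\end{prop}

\begin{proof}
Put $\rho=\delta/L$. Let $x\in X$. By (x2), for $\delta'<\delta$ the boundary of $f(B(x,\delta'))$ is at distance at least $\delta'/L$ from $f(x)$. Hence there is a branch
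$$\psi_x:B(f(x),\rho)\to B(x,\delta)$$
of $f^{-1}$ with $\psi_x(f(x))=x$, and it is $L$-Lipschitz.

Let $\mu$ be the Brownian loop measure and $c_1,c_2$ the absolute constants of Lemma \ref{l-loops}. For $s>0$ define a Borel set of loops by
$$\LL(s)=\{\ell:\ \ell\cap X\neq\emptyset,\ \ \ell\not\subset W,\ \ \diam\ell<s\}.$$
Every loop of $\LL(\delta)$ lies in $B(0,R+\delta)$ and has diameter at least $\dist(X,\C\setminus W)>0$. By Lemma \ref{l-loops}(1),
\begin{equation}\label{eq-finite}
\mu(\LL(\delta))<\infty,\qquad
\mu(\LL(\delta)\setminus\LL(\rho))\le M:=c_1\Big(\frac{R+\delta}{\rho}\Big)^2 .
\end{equation}
For a loop $\ell$, let $n(\ell)$ be the number of loops $\ell'\in\LL(\delta)$ with $f\circ\ell'=\ell$.

\medskip
{\bf Claim 1.} {\it The set of loops $\ell\in\LL(\rho)$ with $n(\ell)\ge2$ has measure at most $M$.}
\medskip

First we check that $n\ge1$ on $\LL(\rho)$. Let $\ell\in\LL(\rho)$. Since $f(X)=X$, the loop $\ell$ passes through $f(x)$ for some $x\in X$, so $\ell\subset B(f(x),\rho)$. The loop $\ell'=\psi_x\circ\ell$ passes through $x$ and has diameter less than $L\rho=\delta$. It is not contained in $W$, because $f(W)=W$ and $\ell\not\subset W$. Thus $\ell'\in\LL(\delta)$.

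Each loop of $\LL(\delta)$ lies in one of the disks $B(x,\delta)$, $x\in X$, and $f$ is univalent on these disks. So Lemma \ref{l-loops}(3) gives
$$\mu(\LL(\delta))=\int n\,d\mu\ \ge\ \mu(\LL(\rho))+\mu\{\ell\in\LL(\rho):n(\ell)\ge2\}.$$
By (\ref{eq-finite}) we may subtract $\mu(\LL(\rho))$ from both sides, and Claim 1 follows.

\medskip
Fix an integer $k$ with $c_2k>M$ and put $s_0=2^{-k}\rho/8$. This number depends only on $R$, $\delta$ and $L$.

\medskip
{\bf Claim 2.} {\it If $x,y\in X$ and $|f(x)-f(y)|<s_0$, then $|x-y|<\delta$.}
\medskip

Suppose that $|x-y|\ge\delta$. Let $v=f(x)$, and let $\mathcal S$ be the set of loops that lie in the annulus $\{s_0<|z-v|<\rho/8\}$ and have non-zero winding number about $v$. By Lemma \ref{l-loops}(2), $\mu(\mathcal S)\ge c_2k>M$. We shall contradict Claim 1 by showing that every $\ell\in\mathcal S$ belongs to $\LL(\rho)$ and has $n(\ell)\ge2$.

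The continuum $X$ is not contained in $\overline{B(x,\delta/2)}$. Therefore the component $X_x$ of $X\cap\overline{B(x,\delta/2)}$ that contains $x$ reaches the circle $|z-x|=\delta/2$. Define $X_y$ in the same way. Each of the continua $f(X_x)$, $f(X_y)$ contains a point of $B(v,s_0)$ and, by (x2), a point at distance at least $\rho/2-s_0>\rho/8$ from $v$. A loop $\ell\in\mathcal S$ has non-zero winding number about the first point and zero winding number about the second. Hence
\begin{equation}\label{eq-meets}
\ell\cap f(X_x)\neq\emptyset,\qquad \ell\cap f(X_y)\neq\emptyset .
\end{equation}
Further, $\ell\subset B(f(x),\rho/4)\cap B(f(y),\rho/4)$. So the two lifts
$$\ell_x=\psi_x\circ\ell\subset B(x,\delta/4),\qquad \ell_y=\psi_y\circ\ell\subset B(y,\delta/4)$$
are defined. They are disjoint and have diameter less than $\delta$. By (\ref{eq-meets}) and the injectivity of $f$ on $B(x,\delta)$ and on $B(y,\delta)$, the loop $\ell_x$ meets $X_x$ and the loop $\ell_y$ meets $X_y$.

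Next, $\ell\not\subset W$. Indeed, assume that $\ell\subset W$, and let $h:W\to W$ be the inverse of $f|_W$. On the connected set $\ell$, both $h$ and $\psi_x$ are continuous right inverses of $f$. They agree at the points of $\ell\cap f(X_x)$, since $X_x\subset W$. The subset of $\ell$ where they agree is closed, and it is open because $f$ is injective on the open set $W$. So $\psi_x=h$ on $\ell$. Likewise $\psi_y=h$ on $\ell$, which is impossible as $\ell_x$ and $\ell_y$ are disjoint.

Thus $\ell\in\LL(\rho)$. Since $f(W)=W$, neither $\ell_x$ nor $\ell_y$ is contained in $W$, and both belong to $\LL(\delta)$. So $n(\ell)\ge2$, and Claim 2 is proved.

\medskip
Choose $\eps>0$ with $2L\eps<s_0$ and $(2L^2+1)\eps<\delta$. Let $f(z)=f(z')$, where $|z-x|<\eps$, $|z'-y|<\eps$ and $x,y\in X$. Then $|f(x)-f(y)|\le2L\eps<s_0$. By Claim 2, $y\in B(x,\delta)$, and then $|x-y|\le2L^2\eps$ by (x2). So $z$ and $z'$ both lie in $B(x,\delta)$, and $z=z'$.
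\end{proof}

\begin{remark}\label{r-x2}
If $f$ is holomorphic, finite and free of critical points near a compact set $Z\subset\C$, then there are $\delta$ and $L$ for which (x2) holds at all points of $Z$. The reason is that $(f(z)-f(z'))/(z-z')$ extends continuously to the diagonal and does not vanish there.
\end{remark}

\section{Proof of Theorem \ref{thm-mainstep}}\label{s-mainstep}

In this section and the next one we write $f$ for $f^p$. After replacing $w$ by $a/w$ and $\alpha$ by $-\alpha$ if necessary, we have a conformal embedding $\phi:\{a<|w|<1\}\to\Delta$, with $0\le a<1$, such that
$$f(\phi(w))=\phi(e^{2\pi i\alpha}w)$$
and $\Gamma$ is the set of limit points of $\phi(w)$ as $|w|\to1$. By continuity, $f(\Gamma)=\Gamma$.

Fix $a<a'<b<1$, and conjugate by a M\"obius map so that $\infty\in\phi(\{a<|w|<a'\})$. For $b<r<1$ put
$$X_r=\phi(\{b\le|w|\le r\}),\qquad X=\overline{\textstyle\bigcup_r X_r}=\phi(\{b\le|w|<1\})\cup\Gamma .$$
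These are continua in $\C$, and $f$ maps each of them onto itself. By assumption $f$ has no critical point on $X$. By Remark \ref{r-x2}, all the $X_r$ satisfy (x2) with the same $\delta$ and $L$. They lie in a common disk $B(0,R)$, and they satisfy (x1) with $W=\phi(\{a'<|w|<1\})$.

By Proposition \ref{p-inj}, $f$ is injective in the $\eps$-neighborhood of $X_r$, where $\eps$ does not depend on $r$. As $r\to1$, these neighborhoods increase to the $\eps$-neighborhood of $X$. Hence $f$ is injective in the latter. \qed

\section{Proof of Theorem \ref{thm-m}}\label{s-thm-m}

What remains is in essence the argument of Ghys \cite{G} and Herman \cite{H2}. We give it in full, since our map is defined only near $\Gamma$ and $\Gamma$ may have many complementary components.

Assume that the first return map, again denoted by $f$, has no critical point on $\Gamma$. We keep the notation of Section \ref{s-mainstep}, where $f$ was shown to be univalent in the $\eps$-neighborhood of $X$. Let $N$ be the $\eps/2$-neighborhood of $X$. By (q1) of Appendix \ref{a-circle}, there is a $K$-quasiconformal homeomorphism $F:\hC\to\hC$ with $F=f$ on $N$.

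Since $F(X)=X$, the map $F$ permutes the components of $\hC\setminus X$. Call a component \emph{large} if it is not contained in $N$. As $\hC\setminus N$ is compact, the number $m$ of large components is finite.

\medskip
{\bf Claim.} {\it Let $G$ be a component of $\hC\setminus X$ with $F^q(G)=G$, $q\ge1$. Then there is a closed Jordan domain $E_G\subset G$ such that $G\setminus N\subset E_G$ and $F^q(E_G)=E_G$.}
\medskip

Note that $G\setminus N$ is a compact subset of $G$. For $a<r<1$, let $D_r$ be the closed Jordan domain in $\hC$ that is bounded by $\phi(\{|w|=r\})$ and is disjoint from $\Gamma$. If $\partial D_r\subset N$, then $F$ preserves both $\partial D_r$ and $\Gamma$, so $F(D_r)=D_r$.

One component of $\hC\setminus X$ is the interior of $D_b$. For this component take $E_G=D_r$, with $r<b$ close to $b$.

Any other $G$ is a component of $\hC\setminus Y$, where $Y=D_b\cup X$ is the Hausdorff limit of the $D_r$ as $r\to1$. The map $F^q$ is conformal near $\partial G\subset X$. Let $\pi:\D\to G$ be a Riemann map. By Lemma \ref{l-circle}, the map $g=\pi^{-1}\circ F^q\circ\pi$ extends holomorphically across the unit circle, and its restriction to the circle is an analytic diffeomorphism with rotation number $\pm q\alpha$. By Lemma \ref{l-H}, this diffeomorphism is analytically conjugate to a rotation. The conjugacy extends conformally to a neighborhood of the circle, where it still conjugates $g$ to the rotation. Hence $\D$ is exhausted by closed Jordan domains that $g$ maps onto themselves. We take for $E_G$ the image under $\pi$ of a large enough one. This proves the Claim.

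\medskip
Let $E$ be the union of all iterates of the sets $E_G$, over all large periodic components $G$ and over $G=\operatorname{int}D_b$. It is a finite union of closed Jordan domains, it is disjoint from $X$, and $F(E)=E$. Let $V$ be the component of $\hC\setminus E$ containing $X$. Then $F(V)=V$.

A point of $V\setminus N$ lies in a large component that is not periodic, and an orbit visits each such component at most once. So the orbit of any point of $V$ is outside $N$ at most $m$ times. Since $F$ is conformal on $N$, all the maps $F^n|_V$, $n\ge0$, are $K^m$-quasiconformal. They omit $E$, so by (q2) they are equicontinuous.

As $F^n(X)=X$ and $X$ is compact, there is a neighborhood $N'$ of $X$ with $F^n(N')\subset N$ for all $n\ge0$. Then all iterates $f^n$ are defined on $N'$ and coincide there with $F^n$. They take values in the bounded set $N$, whose closure lies in the domain of the first return map. It follows that $\Gamma\subset N'$ lies in the Fatou set of the original map. This is impossible, because $\Gamma$ is a part of the boundary of a Fatou component.

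Thus the first return map has a critical point on $\Gamma$, and the theorem follows from the chain rule. \qed

\section{Proof of Theorem \ref{thm-hedgehog}}\label{s-hedgehog}

Choose a coordinate in which $z_0=0$ and $\infty$ is a critical point of $f$. Write $f'(0)=e^{2\pi i\alpha}$. For $|\lambda|=1$, the map $\lambda f$ has the same critical points as $f$. By a \emph{subdisk} of a Siegel disk we mean the image of a closed disk $\{|w|\le r\}$, $0<r<1$, under the linearizing map.

\begin{prop}\label{p-limit}
Let $f_j=\lambda_jf$, where $|\lambda_j|=1$ and $\lambda_j\to1$. Suppose that each $f_j$ has a Siegel disk centered at $0$, and let $D_j$ be a subdisk of it. If the $D_j$ converge in the Hausdorff metric to a set $Y\neq\{0\}$ that contains no critical point of $f$, then $Y$ is a Siegel compactum of $f$.
\end{prop}

\begin{proof}
The set $Y$ is a continuum in $\C$, it contains $0$, and $f(Y)=Y$. Apply Remark \ref{r-x2} to $f$ and a small compact neighborhood of $Y$. For large $j$, the pairs $(f_j,D_j)$ then satisfy (x2) with the same constants. They satisfy (x1) with $W$ the Siegel disk of $f_j$. By Proposition \ref{p-inj}, the map $f_j$, and hence $f$, is injective in the $\eps$-neighborhood of $D_j$, with $\eps$ independent of $j$. So $f$ is injective in a neighborhood of $Y$.

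It remains to prove that $\hC\setminus Y$ is connected. By (q1), there is a quasiconformal homeomorphism $F$ of $\hC$ that equals $f$ on a bounded neighborhood $N$ of $Y$. It permutes the components of $\hC\setminus Y$. For large $j$ the map $F_j=\lambda_jF$ equals $f_j$ on $D_j$, so Lemma \ref{l-circle} applies to the sequence $(F_j,D_j)$.

\medskip
{\it Step 1. At most one component of $\hC\setminus Y$ is periodic, and $Y$ contains no parabolic periodic point of $f$.}

Fix $q\ge1$. The fixed points of $F^q$ on $Y$ are isolated fixed points of a holomorphic map, so each has index at least $1$. The other fixed points of $F^q$ form a compact subset of $\hC\setminus Y$ and lie in components $G$ with $F^q(G)=G$. By Lemma \ref{l-circle}, on any such component $F^q$ is conjugate to a map of $\D$ that extends to a homeomorphism of $\overline\D$ without fixed points on the circle. So the fixed point index of $F^q$ on $G$ equals $1$. The Lefschetz--Hopf formula on the sphere now reads
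$$\#\{G:F^q(G)=G\}+\sum_{z\in Y,\ f^q(z)=z}\ind(z,f^q)=2 .$$
The point $0$ contributes $1$ to the sum. Two periodic components would contribute $2$ more for a suitable $q$, and a parabolic point would contribute at least $2$ more. Both are therefore excluded.

\medskip
{\it Step 2. $Y$ contains no attracting periodic point of $f$.}

Otherwise there are a small disk $B$ centered on $Y$ and $q\ge1$ with $f^q(\overline B)\subset B$. For large $j$ we have $f_j^q(\overline B)\subset B$ as well, so $B$ lies in an attracting basin of $f_j$. But for large $j$ the disk $B$ meets $D_j$, which lies in a Siegel disk of $f_j$.

\medskip
{\it Step 3. Every component of $\hC\setminus Y$ is periodic.}

Let $G$ be a component that is not periodic. The components $F^n(G)$ are pairwise distinct, and all but finitely many components lie in $N$. Replacing $G$ by an iterate, we may assume that $F^n(G)\subset N$ for all $n\ge0$. Then $f^n=F^n$ on $G$, and $G$ lies in the Fatou set of $f$ by Montel's theorem.

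Let $z\in G$. A compact subset of $\hC\setminus Y$ meets only finitely many components, so $\dist(f^n(z),Y)\to0$. By Sullivan's theorem \cite{Su} and the classification of periodic Fatou components \cite{Mi}, the orbit of $z$ either converges to an attracting or parabolic cycle, or lands in a rotation domain. In the first case the cycle lies in $Y$, contrary to Steps 1 and 2. In the second case some point $f^n(z)$ is recurrent, so its orbit returns to the open set $F^n(G)$. This is again a contradiction.

\medskip
By Steps 1 and 3, $\hC\setminus Y$ has only one component.
\end{proof}

For part (a) of Theorem \ref{thm-hedgehog}, take $\lambda_j=1$ and let the subdisks $D_j$ exhaust $\Delta$. Then $Y=\overline\Delta$.

For part (b), choose Diophantine numbers $\alpha_j\to\alpha$ and put $\lambda_j=e^{2\pi i(\alpha_j-\alpha)}$. By Siegel's theorem, $f_j=\lambda_jf$ has a Siegel disk $\Delta_j$ centered at $0$. By Theorem \ref{thm-m}, $\partial\Delta_j$ meets the critical set $C_f$ of $f$. Let $\eta>0$ be smaller than the spherical distance from $0$ to $C_f$. By continuity, $\Delta_j$ has a subdisk $D_j$ at spherical distance exactly $\eta$ from $C_f$. A subsequence of $(D_j)$ converges to a continuum $Y$ at distance $\eta$ from $C_f$. In particular $Y\ne\{0\}$, and $Y$ is a Siegel compactum by Proposition \ref{p-limit}. Since $\eta$ can be arbitrarily small, (b) follows. \qed

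\appendix

\section{The Brownian loop measure}\label{a-loops}

A \emph{loop} is a continuous map from the circle to $\C$, considered up to an orientation preserving change of parameter. Loops carry the usual metric, the infimum of the uniform distances between parametrizations. We use the same letter for a loop and for its trace.

Let $\mathbf P_{z,t}$ be the law of the planar Brownian bridge of duration $t$ from $z$ to $z$, regarded as a probability measure on loops. The \emph{Brownian loop measure} is
\begin{equation}\label{eq-mu}
\mu=\int_\C\int_0^\infty\mathbf P_{z,t}\,\frac{dt}{2\pi t^2}\,dA(z),
\end{equation}
where $A$ is the area.

\begin{theorem}[Lawler and Werner \cite{LW}]\label{thm-LW}
Let $g:D\to D'$ be a conformal isomorphism between plane domains. Then $\ell\mapsto g\circ\ell$ carries the restriction of $\mu$ to the loops in $D$ onto the restriction of $\mu$ to the loops in $D'$.
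\end{theorem}

\begin{lemma}\label{l-loops}
There are constants $c_1,c_2\in(0,\infty)$ for which the following hold.
\begin{enumerate}
\item For $R,s>0$, the loops in $B(0,R)$ of diameter at least $s$ have measure at most $c_1(R/s)^2$.
\item For $v\in\C$, $s>0$ and an integer $k\ge1$, the loops in $\{s<|z-v|<2^ks\}$ with non-zero winding number about $v$ have measure at least $c_2k$.
\item Let $f$ be holomorphic, and let $\MM$ be a Borel set of loops, each of which lies in an open disk on which $f$ is univalent. Then
$$\mu(\MM)=\int\#\{\ell'\in\MM:\ f\circ\ell'=\ell\}\,d\mu(\ell).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\xi$ be the diameter of a bridge of duration $1$. It has Gaussian tails, so $\mathbf E\xi^2<\infty$. The diameter of a bridge of duration $t$ has the law of $\sqrt t\,\xi$. By (\ref{eq-mu}), the measure in question is at most
$$\pi R^2\int_0^\infty\mathbf P(\sqrt t\,\xi\ge s)\,\frac{dt}{2\pi t^2}=\frac{R^2}{2s^2}\,\mathbf E\xi^2 .$$

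(2) Let $c_2$ be the measure of the loops in $\{1<|z|<2\}$ with non-zero winding number about $0$. It is finite by (1). It is positive because a bridge based at $z$ stays, with positive probability, uniformly close to any prescribed closed path based at $z$. By Theorem \ref{thm-LW} for similarities, each of the $k$ disjoint annuli $\{2^{j}s<|z-v|<2^{j+1}s\}$, $0\le j<k$, contributes $c_2$.

(3) Let $B_1,B_2,\dots$ be the disks with rational centers and radii on which $f$ is univalent. Every loop of $\MM$ is compact, so it lies in one of them. Let $\MM_i$ be the set of loops of $\MM$ for which $B_i$ is the first such disk. The map $\ell'\mapsto f\circ\ell'$ is a homeomorphism from the loops in $B_i$ onto the loops in $f(B_i)$. So it is injective on $\MM_i$, the image $f(\MM_i)$ is a Borel set, and $\mu(f(\MM_i))=\mu(\MM_i)$ by Theorem \ref{thm-LW}. The integrand in (3) is the sum of the indicator functions of the sets $f(\MM_i)$, and the formula follows.
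\end{proof}

\section{Circle maps of complementary components}\label{a-circle}

We use three classical facts on quasiconformal maps, all contained in \cite[Chapter II]{LV}.
\begin{enumerate}
\item[(q1)] If $f$ is a conformal embedding of a plane domain $\Omega$ and $Z\subset\Omega$ is compact, then some quasiconformal homeomorphism of $\hC$ coincides with $f$ on $Z$.
\item[(q2)] The $K$-quasiconformal embeddings of a domain into $\hC$ that omit two given points form an equicontinuous family in the spherical metric.
\item[(q3)] A $K$-quasiconformal homeomorphism $g$ of $\D$ extends to a homeomorphism of $\overline\D$. If $g(0)$ ranges over a compact subset of $\D$, the extensions are equicontinuous on $\overline\D$.
\end{enumerate}

Obtaining an analytic circle map by uniformization and reflection is a standard device, see \cite{G}, \cite{H2}, \cite{PM}, \cite{L}. The next lemma also identifies its rotation number.

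\begin{lemma}\label{l-circle}
Let $F_j$ and $F$ be $K$-quasiconformal homeomorphisms of $\hC$, with $F_j\to F$ uniformly. Let $D_j$ be closed Jordan domains such that $F_j(D_j)=D_j$ and $F_j|_{\partial D_j}$ has rotation number $\alpha_j$. Assume that $\alpha_j\to\alpha$ and that the $D_j$ converge in the Hausdorff metric to a non-degenerate continuum $Y$. Let $G$ be a component of $\hC\setminus Y$ with $F^q(G)=G$, and let $\pi:\D\to G$ be a Riemann map.

Then $g=\pi^{-1}\circ F^q\circ\pi$ extends to a homeomorphism of $\overline\D$ with rotation number $\pm q\alpha$ on $\partial\D$. If $F^q$ is conformal near $\partial G$, then $g$ extends holomorphically across $\partial\D$, and $g|_{\partial\D}$ is an analytic diffeomorphism.
\end{lemma}

\begin{proof}
The domain $G$ is simply connected, being a complementary component of a continuum. The points with a neighborhood that misses $D_j$ for all large $j$ are exactly the points of $\hC\setminus Y$, and the same is true along any subsequence. So the domains $\hC\setminus D_j$ converge to $G$ in the sense of Carath\'eodory, with respect to $\pi(0)$. By the kernel theorem, suitably normalized Riemann maps $\pi_j:\D\to\hC\setminus D_j$ satisfy $\pi_j\to\pi$ and $\pi_j^{-1}\to\pi^{-1}$, locally uniformly in $\D$ and in $G$ respectively.

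Hence the $K^q$-quasiconformal homeomorphisms $g_j=\pi_j^{-1}\circ F_j^q\circ\pi_j$ of $\D$ converge to $g$ locally uniformly. By (q3), they converge uniformly on $\overline\D$. Since $\partial D_j$ is a Jordan curve, $\pi_j$ extends to a homeomorphism between the closures. So $g_j|_{\partial\D}$ is conjugate to $F_j^q|_{\partial D_j}$ and has rotation number $\pm q\alpha_j$. The rotation number is continuous under uniform convergence, and the first assertion follows.

If $F^q$ is conformal near $\partial G$, then $g$ is conformal outside a compact subset of $\D$. By reflection, it extends to an injective holomorphic map of a neighborhood of $\partial\D$.
\end{proof}

\begin{lemma}\label{l-H}
If $\alpha\in\HH$, then $\pm q\alpha\in\HH$ for every integer $q\ge1$.
\end{lemma}

\begin{proof}
Reversing the orientation of the circle accounts for the sign. Let $\tilde g:\R\to\R$ be a lift of an analytic circle diffeomorphism, with translation number $q\alpha$. The map $u(x)=\tilde g(qx)/q$ commutes with $x\mapsto x+1/q$ and has translation number $\alpha$. So there is an analytic diffeomorphism $H$ of $\R$ with $H(x+1)=H(x)+1$ and $H\circ u=H+\alpha$.

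The function $H(x+1/q)-H(x)$ is continuous, $1$-periodic and $u$-invariant. Since $u$ is minimal on the circle, this function is constant, and the constant must be $1/q$. Then $x\mapsto qH(x/q)$ commutes with $x\mapsto x+1$ and conjugates $\tilde g$ to the translation by $q\alpha$.
\end{proof}

\begin{thebibliography}{PRW}

\bibitem[BF]{BF} A. M. Benini and N. Fagella, \emph{Singular values and bounded Siegel disks}, Math. Proc. Cambridge Philos. Soc. 165 (2018), 249--265.

\bibitem[Che]{Che} D. Cheraghi, \emph{Topology of irrationally indifferent attractors}, arXiv:1706.02678.

\bibitem[CR]{CR} A. Ch\'eritat and P. Roesch, \emph{Herman's condition and Siegel disks of bi-critical polynomials}, Comm. Math. Phys. 344 (2016), 397--426.

\bibitem[Chi]{Chi} D. K. Childers, \emph{Are there critical points on the boundaries of mother hedgehogs?}, in: Holomorphic Dynamics and Renormalization, Fields Inst. Commun. 53, Amer. Math. Soc., 2008, 75--87.

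\bibitem[D1]{D1} A. Douady, \emph{Syst\`emes dynamiques holomorphes}, Ast\'erisque 105--106 (1983), 39--63.

\bibitem[D2]{D2} A. Douady, \emph{Disques de Siegel et anneaux de Herman}, Ast\'erisque 152--153 (1987), 151--172.

\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[G]{G} \'E. Ghys, \emph{Transformations holomorphes au voisinage d'une courbe de Jordan}, C. R. Acad. Sci. Paris S\'er. I Math. 298 (1984), 385--388.

\bibitem[GS]{GS} J. Graczyk and G. \'Swi\k{a}tek, \emph{Siegel disks with critical points in their boundaries}, Duke Math. J. 119 (2003), 189--196.

\bibitem[H1]{H1} M. R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem[H2]{H2} M. R. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985), 593--612.

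\bibitem[LSW]{LSW} G. F. Lawler, O. Schramm and W. Werner, \emph{Conformal restriction: the chordal case}, J. Amer. Math. Soc. 16 (2003), 917--955.

\bibitem[LW]{LW} G. F. Lawler and W. Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields 128 (2004), 565--588.

\bibitem[LV]{LV} O. Lehto and K. I. Virtanen, \emph{Quasiconformal Mappings in the Plane}, 2nd ed., Springer, 1973.

\bibitem[L]{L} G. Levin, \emph{Polynomial-like dynamics of analytic maps}, arXiv preprint, August 2025.

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton Univ. Press, 2006.

\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997), 243--294.

\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004), 1--52.

\bibitem[PRW]{PRW} N. Prochorov, L. Rempe and J. Waterman, \emph{Absence of bounded-orbit wandering domains}, arXiv:2609.28279.

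\bibitem[R]{R} J. T. Rogers, Jr., \emph{Diophantine conditions imply critical points on the boundaries of Siegel disks of polynomials}, Comm. Math. Phys. 195 (1998), 175--193.

\bibitem[SY]{SY} M. Shishikura and F. Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, arXiv:1608.04106.

\bibitem[Su]{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. 122 (1985), 401--418.

\bibitem[W]{W} Y. Wang, \emph{A note on Loewner energy, conformal restriction and Werner's measure on self-avoiding loops}, Ann. Inst. Fourier 71 (2021), 1791--1805.

\bibitem[Ye]{Ye} Z. Ye, \emph{Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products}, arXiv:2609.30067.

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in: Dynamical Systems and Small Divisors, Lecture Notes in Math. 1784, Springer, 2002, 125--173.

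\bibitem[Z1]{Z1} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011), 421--466.

\bibitem[Z2]{Z2} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.

\end{thebibliography}

\end{document}
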